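\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cs}{\mathbb{C}^*}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\MCB}{\mathcal{M}^\times}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Ind}{Ind}

\title{Aganagic's invariant is Webster homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

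\begin{abstract}
Aganagic has proposed that the link homology theories of a simply laced Lie algebra come from monodromy acting on Fukaya-Seidel categories of Coulomb branches. LePage and Shende proved this for $\mathfrak{sl}_2$, by matching the monodromy with Webster's diagrammatic braid group action.

We match the two actions for every ADE quiver, every dimension vector, and all dominant weights. The identification holds over $\Z[u,\hbar]$, for the whole annular braid group, and with all higher coherences. We also characterize the cup objects by their Floer cohomology with the generating Lagrangians. The resulting pairings compute Webster's link homology in every ADE type, and in particular Khovanov-Rozansky homology.
\end{abstract}

\section{Introduction}

Khovanov's categorification of the Jones polynomial \cite{Kh} was extended to $\mathfrak{sl}_N$ by Khovanov and Rozansky \cite{KR}, and to all simple Lie algebras and all finite dimensional representations by Webster \cite{Web17}. These theories are defined by algebra. The search for definitions by Floer theory began with Seidel and Smith \cite{SS}, whose invariant is Khovanov homology in characteristic zero \cite{AS}. Manolescu's analogue for $\mathfrak{sl}_N$ \cite{Man} has not, to our knowledge, been identified with the Khovanov-Rozansky theory.

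Aganagic \cite{Aga2, AgaICM} has given a different proposal, uniform in the Lie algebra. Let $\Gamma$ be an ADE quiver, $\vec d$ a dimension vector, and $\MCB=\MCB(\Gamma,\vec d)$ the multiplicative Coulomb branch \cite{BFN}. A configuration $\ba$ of labelled `red' points in $\Cs$ determines a potential $\mathcal W_\ba$ on $\MCB$. Moving $\ba$ gives an action $\rho_A$ of annular braids on the Fukaya-Seidel categories of these potentials. The proposed link invariant is the Hom between a `cup' object and a braided cup object.

Aganagic, Danilenko, Li, Shende and Zhou \cite{ADLSZ} constructed an embedding
\begin{equation}\label{embedding}
\bA:\Perf\cC_{\arg\ba}\hookrightarrow Fuk(\MCB,\mathcal W_\ba),\qquad \theta\mapsto T_\theta,
\end{equation}
where $\cC_{\arg\ba}$ is a cylindrical KLRW category and $T_\theta$ is a Lagrangian attached to a collection of rays in $\Cs$. We denote its image by $\cF_\ba$. The source carries Webster's braid action $\rho_W$, defined by diagrammatic bimodules \cite{Web17, Web22}.

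LePage and Shende \cite{LS} proved that \eqref{embedding} intertwines $\rho_W$ and $\rho_A$ when $\Gamma$ is a single vertex, and deduced that the invariant is then Khovanov homology. They left open whether the higher coherences of the two actions agree \cite[Rem.~9.2]{LS}. Natural transformations between the braiding functors have since been studied for one vertex and $d=1$ \cite{Tong}. In higher rank, agreement with Khovanov-Rozansky homology is recorded as an expectation in \cite[Sec.~1.3]{Aga3}.

We allow a red point to be labelled by any dominant weight. Geometrically, it then stands for a tight cluster of points with fundamental labels. Our main result is:

\begin{theorem}\label{main}
For every ADE quiver, dimension vector, and labelling of the red points by dominant weights, the embedding \eqref{embedding} intertwines $\rho_W$ and $\rho_A$. The intertwining is linear over $\Z[u,\hbar]$ and respects the gradings. It is coherent: it is an equivalence of local systems of $\infty$-categories on the configuration space of red points in $\Cs$.
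\end{theorem}

For links, set $u=\hbar=1$ and work over a field. Take $2\ell$ red points on the unit circle, labelled in order by $\lambda_1,\lambda_1^*,\dots,\lambda_\ell,\lambda_\ell^*$, where $\lambda^*=-w_0\lambda$. Define $\vec d$ by $\sum d_i\alpha_i=\sum(\lambda_k+\lambda_k^*)$, and join each pair $\lambda_k,\lambda_k^*$ by an arc of the circle. Say that a module $L$ over $\cF_\ba$ is \emph{supported on the arcs} if $\Hom(T_\theta,L)=0$ whenever some ray of $T_\theta$ misses all the arcs. Its \emph{rank} is the sum of $\dim H^*\Hom(T_\theta,L)$ over the isotopy classes of $\theta$.

\begin{theorem}\label{links}
Up to shift, there is a unique nonzero module $\cup_A$ of least rank supported on the arcs. It is the image of Webster's cup $\cup_W$. If the $\lambda_k$ are minuscule, it is an object of $\cF_\ba$.

If $\beta$ is an ordinary braid between two such configurations, with plat closure $\overline\beta$, then
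\[
H^*\Hom(\rho_A(\beta)\cup_A,\ \cup_A')\cong\mathcal K(\overline\beta)^\vee
\]
as bigraded vector spaces, up to an overall shift. Here $\mathcal K$ is Webster's link homology and $\vee$ is the graded dual.
\end{theorem}

For $\mathfrak{sl}_N$ with fundamental labels, $\mathcal K$ is (colored) Khovanov-Rozansky homology \cite{MW}, and dualizing amounts to taking the mirror link.

One geometric question remains. For $\mathfrak{sl}_2$, the object $\cup_A$ is a product of figure-eights \cite[Sec.~10]{LS}. In higher rank we obtain it as an object of the split-closed derived Fukaya category (or as a module, for non-minuscule labels), and we do not prove that a single Lagrangian represents it. See Remark \ref{branes}.

\vspace{2mm}

The proof of Theorem \ref{main} needs no new disk counts. The half twist of two red points does nothing to those $T_\theta$ with no ray between the two. If there are $n$ rays between them, surgery breaks the twisted Lagrangian into $3^n$ pieces. This decomposition is mentioned in \cite{LS}, and avoided there because its maps are hard to determine. We show that one only needs the \emph{degrees} of the pieces. Webster's bimodule has a resolution with the same $3^n$ terms (Section \ref{sec:cube}), and it follows that any equivalence with these two properties is Webster's functor (Section \ref{sec:recognition}). This is a form of Aganagic's suggestion \cite[Sec.~8]{Aga2} that the braiding should be determined by perverse data in the sense of Chuang and Rouquier \cite{CR}.

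Sections \ref{sec:KLRW} and \ref{sec:Fuk} state what we use about KLRW categories and Fukaya categories. Theorem \ref{main} is proved in Section \ref{sec:braiding}, and Theorem \ref{links} in Section \ref{sec:cups}.

\section{KLRW diagrammatics}\label{sec:KLRW}

In Sections \ref{sec:KLRW}--\ref{sec:recognition}, $\Gamma$ may be any quiver without loops or multiple edges. Put $\Lambda=\Z[u,\hbar]$. A dominant weight $\lambda$ is a tuple of nonnegative integers $\lambda^i$ indexed by the vertices.

\subsection{Generators and relations}

Let $F$ be a nonempty finite set of red points on $\R/\Z$, labelled by dominant weights. An object of the KLRW category $\cC_F$ is a configuration of black points in the complement of $F$, of which $d_i$ are labelled $i$. The space $\cC_F(\theta',\theta)$ of morphisms $\theta'\to\theta$ is spanned over $\Lambda$ by isotopy classes of strand diagrams on the cylinder, with $\theta'$ on top and $\theta$ at the bottom. Red strands are vertical, and black strands may carry dots. We write $fg$ for $f$ stacked on top of $g$.

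Call two black strands \emph{alike} if they have the same label. Given a black strand with label $i$ and dot $x$, and a strand $s$ not alike to it, put
\[
Q_s(x)=\begin{cases}
u(x-x') & s\text{ is black, with dot $x'$ and label $j$, and }j\to i,\\
u(x'-x) & s\text{ is black, with dot $x'$ and label $j$, and }i\to j,\\
(ux)^{\lambda^i} & s\text{ is red, with label }\lambda,\\
1&\text{otherwise.}
\end{cases}
\]
On consecutive strands, write $x_k$ for the dots and $\psi_k$ for the crossings. The relations are:
\begin{enumerate}
\item Dots slide through crossings, except that $x_1\psi_1-\psi_1x_2=\psi_1x_1-x_2\psi_1=\hbar$ on alike strands.
\item $\psi_1^2=0$ on alike strands, and $\psi_1^2=Q_s(x)$ otherwise.
\item $\psi_1\psi_2\psi_1-\psi_2\psi_1\psi_2$ is zero, unless the outer strands are alike and the middle strand $s$ is not alike to them. In that case it is $\hbar\,(Q_s(x_1)-Q_s(x_3))/(x_1-x_3)$.
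\end{enumerate}
For fundamental labels these are the relations of \cite[Fig.~1]{ADLSZ}. Replacing the circle by an interval gives the planar category $\cP_F$. Sections \ref{sec:KLRW} and \ref{sec:cube} apply to it as well.

\subsection{Modules and braiding}

Modules are contravariant functors, and we identify $\theta$ with $\cC_F(-,\theta)$. We write $\Hom$ for the derived Hom complex, and $D^{\le0}$ for the complexes without cohomology in positive degrees.

Fix two adjacent red points at positions $r_-<r_+$, labelled $\lambda$ and $\mu$ respectively. We call $(r_-,r_+)$ the \emph{gap}, and write $n(\theta)$ for the number of black points in it. Let $F'$ be obtained by exchanging the two labels. Let $F_0$ be obtained by merging the two points into one, labelled $\lambda+\mu$. Abbreviate the three categories by $\cC,\cC',\cC_0$.

Webster's bimodule $B(\theta',\theta)$, for $\theta'\in\cC'$ and $\theta\in\cC$, is spanned by diagrams in which these two red strands cross once. They are subject to the relations above; in particular a black strand passes freely through the red crossing. The braiding functor is $\bB=B\otimes^L_{\cC}-$, so that $\bB\theta=B(-,\theta)$. A diagram with no dots and no other crossings will be called a \emph{bare crossing}.

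\subsection{Bases}

Fix a set $D$ of names for the black points, $d_i$ of them labelled $i$. A \emph{lift} of an object is a point $p\in\R^D$ projecting to it; we then denote the object by $[p]$. A lift gives a periodic configuration of named points in $\R$. We name the lifted red points too, carrying their names from $F$ to $F'$ along the red crossing.

Two points \emph{interact} if they are black with equal or adjacent labels, or if one is black with label $i$ and the other is red with a label $\nu$ such that $\nu^i>0$. For lifts $p',p$ of objects of $\cC$ or $\cC'$, let $\Sep(p',p)$ be the set of interacting pairs, modulo simultaneous translation, whose order in $p'$ differs from their order in $p$.

A diagram is \emph{taut} if it has no dots, and no two strands cross twice in the universal cover. Let $\psi(p',p)$ be any taut diagram which lifts to a path from $p'$ to $p$. The following is Webster's basis theorem \cite{Web17, Web22}. We recall why it holds over $\Lambda$.

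\begin{lemma}\label{basis}
Each of $\cC(\theta',[p])$ and $B(\theta',[p])$ has a $\Lambda$-basis consisting of the $\psi(p',p)x^e$, where $p'$ runs over the lifts of $\theta'$ and $x^e$ over the monomials in the dots. Modulo $(u,\hbar)$, dots slide freely, $\psi(p',p)$ is independent of choices, and
\begin{equation}\label{nil}
\psi(p'',p')\,\psi(p',p)=\begin{cases}\psi(p'',p)&\text{if }\Sep(p'',p')\cap\Sep(p',p)=\emptyset,\\0&\text{otherwise.}\end{cases}
\end{equation}
Here at most one factor contains the red crossing.
\end{lemma}

\begin{proof}
Taut diagrams with the same lifted ends differ by triple point moves. Such moves produce an empty bigon in any dotless diagram which is not taut. Induction on the number of crossings now gives spanning. Modulo $(u,\hbar)$ the moves have no correction terms, and a bigon is zero if its strands interact and removable if they do not. This gives the second assertion.

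For independence, attach variables $x_k,z_k$ to each black point, and let diagrams act from bottom to top on the fraction field of $\Lambda[x_k,z_k]$. A dot acts by $x_k$. A passage through a fixed marked point of the circle acts by $z_k^{\pm1}$. An alike crossing acts by $\hbar(x_1-x_2)^{-1}(1-s_{12})$, where $s_{12}$ exchanges both pairs of variables. A strand labelled $i$ moving rightward across $s$ acts by $Q_s(x)$ if $s$ is red or has label $j\to i$. All other crossings act by $1$. The relations follow from the twisted Leibniz rule for divided differences.

Each lift $p'$ determines an operator of the form (monomial in $z$)$\cdot$(permutation), and these operators are linearly independent over the fraction field of $\Lambda[x_k]$. The diagram $\psi(p',p)$ acts by a nonzero multiple of its own operator, plus multiples of the operators of taut diagrams with fewer crossings. Independence follows.
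\end{proof}

\begin{lemma}\label{wall}
\begin{enumerate}
\item Splitting the merged red strand defines fully faithful functors $\cC_0\to\cC$ and $\cC_0\to\cC'$, onto the objects with $n=0$.
\item For $\omega\in\cC_0$, stacking with the bare crossing gives isomorphisms $\cC(\omega,\theta)\cong B(\omega,\theta)$ and $\cC'(\theta',\omega)\cong B(\theta',\omega)$, natural in both variables. The bare crossings generate the bimodule $B$.
\item Stacking a diagram without black-black crossings on top is injective. In particular, no nonzero submodule of $B(-,\theta)$ vanishes on $\cC_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation above is faithful, and is unchanged by splitting a red strand. So the functors in (1) are well defined. The maps in (1) and (2) take bases to bases. Any diagram in $B$ can be cut just above and just below its red crossing, which gives generation. A diagram as in (3) acts invertibly in the representation. For the last claim, use the diagram which moves all black points out of the gap to the left.
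\end{proof}

\subsection{Gradings}\label{gradings}

For a diagram, let $\mathsf r$ be the number of alike crossings and $\mathsf x$ the number of dots. Let $\mathsf m$ count the other interacting crossings, a red-black crossing having multiplicity $\nu^i$. The relations are homogeneous for $(\mathsf m,\mathsf r,\mathsf x)$ if
\[
\deg u=(2,0,-1),\qquad\deg\hbar=(0,1,1).
\]
These three gradings are equivalent to the $u$-, $\hbar$- and $J$-gradings of \cite{LS}, which are $\frac12\mathsf m+\mathsf x$, $\mathsf r-\mathsf x$ and $\mathsf m-2\mathsf r+2\mathsf x$. We call $\mathsf m+\mathsf r$ the \emph{length}. It is nonnegative, and $u,\hbar$ have positive length. There are also the winding gradings $C_i$, which count with signs the passages of strands labelled $i$ through the marked point.

We give the bare crossing degree zero. This differs from Webster's normalization by an overall shift, and we will ignore overall shifts throughout.

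\section{A cubical resolution}\label{sec:cube}

Index the faces of the cube $[-1,1]^n$ by their centers $c\in\{-,0,+\}^n$. The dimension $|c|$ of a face is its number of zeros. The next lemma is an instance of the method of cellular resolutions \cite{BS}.

\begin{lemma}\label{cube}
Let $H$ be a set of conditions on a vertex $v$, each of one of the forms
\[
v_k=-,\qquad v_k=+,\qquad (v_j,v_k)=(+,-)\ \text{ with }j<k.
\]
Suppose that some vertex satisfies none of them. For a face $c$, let $H(c)$ be the set of conditions satisfied by at least one vertex of $c$. In the cellular chain complex of the cube, delete every term $c\to c'$ of the differential with $H(c')\neq H(c)$. The result is a direct sum of complexes $E_b$ for $b\subset H$, where $E_b$ is spanned by the faces with $H(c)=b$.

Then $E_\emptyset$ is the chain complex of a contractible subcomplex of the cube, and the other $E_b$ are acyclic.
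\end{lemma}

\begin{proof}
Let $X_b$ be the subcomplex of faces with $H(c)\subset b$. It is nonempty, and a face belongs to it exactly when none of its vertices satisfies a condition of $H\setminus b$.

We claim that $X_b$ is contractible. If it has more than one vertex, let $k$ be the first coordinate which is not constant on it. Take a vertex of $X_b$ and change its $k$-th coordinate to $-$. A condition which becomes true under this change involves only coordinates $\le k$. In those coordinates the new vertex agrees with some vertex of $X_b$. Hence the new vertex lies in $X_b$. Decreasing the $k$-th coordinate therefore deformation retracts $X_b$ onto $X_b\cap\{v_k=-\}$. This is a complex of the same kind with fewer vertices, and the claim follows by induction.

Thus $C_*(X_b,X_\emptyset)$ is acyclic. It has a filtration whose quotients are the $E_{b'}$ with $\emptyset\ne b'\subset b$. Induction on the size of $b$ finishes the proof.
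\end{proof}

Let $\theta\in\cC$ have $n$ black points in the gap, named $1,\dots,n$ from left to right. For a face $c$, define $\theta_c\in\cC'$ by moving these points as follows:
\begin{itemize}
\item those with $c_k=-$ go immediately to the left of $r_-$, in their original order;
\item those with $c_k=0$ stay in the gap, in the \emph{reverse} order;
\item those with $c_k=+$ go immediately to the right of $r_+$, in their original order.
\end{itemize}
Note that $n(\theta_c)=|c|$. We use the same notation with $\cC$ and $\cC'$ exchanged.

\begin{proposition}\label{resolution}
\begin{enumerate}
\item The module $\bB\theta$ has a resolution $0\to K_n\to\dots\to K_0$ with $K_j=\bigoplus_{|c|=j}\theta_c$.
\item The map $\cC(\theta,\theta_1)\to\Hom(\bB\theta,\bB\theta_1)$ is a quasi-isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work modulo $(u,\hbar)$. Choose a lift $p$ of $\theta$ with $r_-<p_1<\dots<p_n<r_+$, and let $p_c$ be the resulting lift of $\theta_c$. Put $\Sigma(c)=\Sep(p_c,p)$. Recall that in $F'$ the point $\mu$ is at $r_-$ and $\lambda$ is at $r_+$. For a vertex $v$, the set $\Sigma(v)$ consists of the interacting pairs among
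\begin{equation}\label{conditions}
(k,\lambda)\ \text{ if }v_k=-;\qquad (k,\mu)\ \text{ if }v_k=+;\qquad (j,k)\ \text{ if $j<k$ and }(v_j,v_k)=(+,-).
\end{equation}
For a general face, the three pairs are reversed when $c_k\ne+$, when $c_k\neq-$, and when $c_j\ne-$ and $c_k\ne+$, respectively. So $\Sigma(c)$ is the union of the $\Sigma(v)$ over the vertices of $c$. Through \eqref{conditions}, any set $H$ of interacting pairs gives a set of conditions as in Lemma \ref{cube}, with $H(c)=H\cap\Sigma(c)$. (Pairs not listed in \eqref{conditions} play no role.)

If $c'$ is a face of $c$, then $\Sep(p_c,p_{c'})=\Sigma(c)\setminus\Sigma(c')$. Define the differential of $K$ by the maps $\psi(p_c,p_{c'})$, with the signs of the cellular chain complex. Define $K_0\to\bB\theta$ by the elements $\psi(p_v,p)$. By \eqref{nil}, this is an augmented complex. Let $m$ be the midpoint of the gap.

\emph{Exactness.} Evaluate at an object $\theta'$. By Lemma \ref{basis}, the augmented complex is a direct sum over the lifts $p'$ of $\theta'$ and the monomials in the dots. A summand has basis the $\psi(p',p_c)$, and augments to $\Z\,\psi(p',p)$. Let $H$ be the complement of $\Sep(p',p)$. A pair in $\Sigma(c)$ lies in $\Sep(p',p_c)$ exactly when it lies in $H$. So by \eqref{nil}, the term $c\to c'$ survives exactly when $H(c)=H(c')$, and the augmentation is nonzero on $v$ exactly when $H(v)=\emptyset$.

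Define $v_k=-$ if $p'_k<m$, and $v_k=+$ otherwise. By \eqref{conditions}, every pair in $\Sigma(v)$ is also reversed in $p'$. Thus $H(v)=\emptyset$, and Lemma \ref{cube} gives exactness.

\emph{Full faithfulness.} The complex $\Hom(K,\bB\theta_1)=\bigoplus_cB(\theta_c,\theta_1)$ is a direct sum over the lifts $q$ of $\theta_1$ and the monomials in the dots. A summand has basis the $\psi(p_c,q)$. This time take $H=\Sep(p,q)$. A pair outside $\Sigma(c')$ lies in $\Sep(p_{c'},q)$ exactly when it lies in $H$. So the summand is the dual of the complex in Lemma \ref{cube}.

Define $v_k=+$ if $q_k<m$, and $v_k=-$ otherwise. By \eqref{conditions}, every pair in $\Sigma(v)$ has the same order in $q$ as in $p$. Thus $H(v)=\emptyset$ again. By Lemma \ref{cube}, the cohomology of the summand is $\Z$ in degree zero, generated by $\sum_{H(v)=\emptyset}\psi(p_v,q)$. By \eqref{nil}, this generator is the image of $\psi(p,q)$.

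\emph{Lifting to $\Lambda$.} Grade by length; the complex above is homogeneous after shifting its terms. Suppose $N$ is a graded module which is flat over $\Lambda$ and bounded below, as $\bB\theta$ is. A homogeneous surjection from a finite sum of objects onto $N/(u,\hbar)$ lifts to a map to $N$, which is surjective by Nakayama's lemma. Its kernel is again flat and bounded below, and reduces to the kernel of the original surjection. Repeating this lifts the resolution. The last kernel reduces to zero and hence vanishes, which proves (1).

The cone of the map in (2) is now a bounded complex of graded free $\Lambda$-modules, bounded below in length. It is acyclic modulo $(u,\hbar)$, so it is acyclic.
\end{proof}

The relations are invariant under turning diagrams upside down, so the proposition also holds for the modules $B(\theta',-)$. Thus $B$ is perfect on both sides, and its two duals are respectively a left and a right inverse to it. This recovers over $\Lambda$ Webster's theorem that $\bB$ is an equivalence.

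\section{Recognizing the braiding}\label{sec:recognition}

\begin{theorem}\label{recognition}
Let $\Phi:\Perf\cC\to\Perf\cC'$ be a $\Lambda$-linear equivalence of dg or $A_\infty$ categories. Suppose that:
\begin{enumerate}
\item[(a)] an isomorphism is given between $\Phi|_{\cC_0}$ and the inclusion $\cC_0\to\cC'$;
\item[(b)] each $\Phi\theta$ is a finite iterated extension of objects of the form $\theta'[n(\theta')]$;
\item[(c)] each $\Phi^{-1}\theta'$ is a finite iterated extension of objects of the form $\theta[-j]$ with $j\le n(\theta')$.
\end{enumerate}
Then there is a unique isomorphism $\eta:\Phi\cong\bB$ whose restriction to $\cC_0$ is the one given by (a) and the bare crossing. If $\Phi$ and (a) are graded, so is $\eta$.
\end{theorem}

\begin{proof}
View $\Phi$ as the complex of bimodules $\Phi(\theta',\theta)=\Hom(\theta',\Phi\theta)$. Since the morphism spaces of $\cC$ and $\cC'$ are free over $\Lambda$, we may work in the derived category of ordinary bimodules. Put $N=H^0\Phi$.

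We first construct $\eta$. Consider the objects of $D^{\le0}$ whose $H^0$ is generated by its values on $\cC_0$. They are closed under extensions, and include every $\theta'[n(\theta')]$. By (b), they include $\Phi\theta$. For $\omega\in\cC_0$, hypothesis (a) and Lemma \ref{wall}(2) give natural isomorphisms
\[
\Phi(\omega,\theta)\cong\Hom(\Phi\omega,\Phi\theta)\cong\cC(\omega,\theta)\cong B(\omega,\theta).
\]
So both $N$ and $B$ are quotients of the underived tensor product
\[
G(\theta',\theta)=\cC'(\theta',-)\otimes_{\cC_0}\cC(-,\theta),
\]
and both quotient maps are isomorphisms for $\theta'\in\cC_0$. By Lemma \ref{wall}(3), the kernel of $G\to N$ maps to zero in $B$. We obtain a surjection of bimodules $N\to B$ whose kernel vanishes for $\theta'\in\cC_0$. Let $\eta$ be the composite $\Phi\to N\to B$.

The objects $\Phi\theta_1$ generate $\Perf\cC'$. To show that $\eta$ is an isomorphism, it therefore suffices to show that
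\begin{equation}\label{test}
\cC(\theta_1,\theta)\cong\Hom(\Phi\theta_1,\Phi\theta)\xrightarrow{\ \eta\ }\Hom(\Phi\theta_1,\bB\theta)
\end{equation}
is a quasi-isomorphism.

By Proposition \ref{resolution}(1), $\bB\theta$ is an iterated extension of the $\theta_c[n(\theta_c)]$. By (c), $\Phi^{-1}$ takes each of these into $D^{\le0}$. So the target of \eqref{test} has no cohomology in positive degrees. It has none in negative degrees, because $\Phi\theta_1\in D^{\le0}$ and $\bB\theta$ is a module.

For the same reason, its $H^0$ is the space of module maps $N(-,\theta_1)\to B(-,\theta)$. By Lemma \ref{wall}(3), each of these factors through $B(-,\theta_1)$. By Proposition \ref{resolution}(2), it is thus $\bB(f)\circ\eta_{\theta_1}=\eta_\theta\circ\Phi(f)$ for a unique $f\in\cC(\theta_1,\theta)$. Hence \eqref{test} is a quasi-isomorphism.

Uniqueness holds because the bare crossings generate $B$. Each step in the construction of $\eta$ respects gradings.
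\end{proof}

\section{Fukaya-Seidel categories of Coulomb branches}\label{sec:Fuk}

From now on $\Gamma$ is of type ADE. We work in the Floer-theoretic setup of \cite{ADLSZ, LS}, and take Fukaya categories to be closed under cones and summands. The facts recalled in this section are stated in those papers for all such $\Gamma$.

\subsection{Objects}

Suppose first that the red labels are fundamental. Let $\mathbf T$ and $W$ be the maximal torus and Weyl group of $\prod GL(d_i)$. Let $\mathbf T_O\subset\mathbf T$ be the locus where no two interacting points of $\Cs$ coincide. The part of $\MCB$ over $\mathbf T_O/W$ has product coordinates \cite[Thm.~1.2]{ADLSZ}
\[
(\xi,y):\MCB_O\cong(\mathbf T^\vee\times\mathbf T_O)/W,\qquad\mathcal W_\ba=\sum\xi_k.
\]
The parameters $\hbar$ and $u$ count intersections of disks with the two kinds of divisors in the complement: those where alike points collide, and the others.

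We draw $\Cs_y$ as a vertical cylinder, so that rays become vertical lines. Reeb chords run leftward at the top and rightward at the bottom. A \emph{multicurve} will be a collection $\gamma$ of disjoint properly embedded arcs, $d_i$ of them labelled $i$, which have vertical ends and avoid $\ba$. Taking the product with a fixed ray in each $\Cs_\xi$ gives an object $L_\gamma$. The vertical lines through the points of $\theta$ give $T_\theta$.

\medskip\noindent\textbf{Monodromy} \cite[Sec.~9]{LS}. As $\ba$ varies, the categories $Fuk(\MCB,\mathcal W_\ba)$ form a local system of graded $\Lambda$-linear categories. If a multicurve $\gamma$ is isotoped along with $\ba$, the objects $L_\gamma$ form a parallel family.

\subsection{Morphisms}\label{morphisms}

\textbf{Embedding} \cite[Thm.~1.7]{ADLSZ}, \cite[Thm.~5.5, Lem.~5.7]{LS}. If the red points have distinct arguments, then $\theta\mapsto T_\theta$ extends to a fully faithful, graded, $\Lambda$-linear functor $\bA_\ba$.

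The wrapped Floer complex between two of the $T_\theta$ lies in degree zero. Its generators are products of chords in the base and fiber cylinders. A generator is determined by a matching of the lines and by the winding of each chord in the base and in the fiber. A dot goes to the chord which winds once in the corresponding fiber. The diagram in which one black point moves monotonically, across any number of strands, goes to the Reeb chord in the base making the same motion. In both cases one takes the identity on the other lines. As in \cite{LS}, the chords and their orientations are specified in the coordinates $(\xi,y)$, without further reference to $\ba$.

\subsection{Cones}

\textbf{Surgery} \cite[Prop.~6.1]{LS}, after \cite{GPS}. Let $\delta_0\sqcup\gamma$ and $\delta_1\sqcup\gamma$ be multicurves, where $\delta_0,\delta_1$ are arcs with the same label. Suppose that the surgery $\delta_0\#\delta_1$ along a Reeb chord $\delta_0\to\delta_1$ is disjoint from $\gamma$. Then there is an exact triangle
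\begin{equation}\label{surgery}
L_{\delta_0\sqcup\gamma}\to L_{\delta_1\sqcup\gamma}\to L_{(\delta_0\#\delta_1)\sqcup\gamma}\xrightarrow{[1]}.
\end{equation}

Cohomological gradings are defined by the product volume form $\bigwedge d\log\xi_k\wedge d\log y_k$; see also \cite{ALR}. So one grades $L_\gamma$ by grading each arc. Give all vertical lines the same standard grading. A chord between standardly graded vertical ends has degree zero. In \eqref{surgery}, the arc $\delta_0\#\delta_1$ is then graded like $\delta_0[1]$ along $\delta_0$ and like $\delta_1$ along $\delta_1$.

\subsection{Dominant weights}

A red point labelled $\lambda$ stands for a cluster of points with distinct arguments, $\lambda^i$ of them labelled $i$. Clusters move by translation and are taken sufficiently small. By Lemma \ref{wall}(1), $\cC_{\arg\ba}$ is the full subcategory of the category with fundamental labels on the objects having no black point within a cluster. Restricting $\bA_\ba$ gives \eqref{embedding}, and defines $\cF_\ba$. For fundamental labels, $\cF_\ba$ contains all the $L_\gamma$ \cite[Cor.~6.2]{LS}. In general, Lemma \ref{zigzag} will show that monodromy preserves $\cF_\ba$.

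\section{Braiding}\label{sec:braiding}

Call $\ba$ \emph{generic} if its points have distinct arguments. The \emph{positive half twist} of two adjacent points is the path in which the left point passes above the right one. This is the clockwise twist, as in \cite{LS}.

\subsection{Objects which avoid the twist}

Let $\ba_0$ be any configuration, and let $F_0$ be obtained from $\arg\ba_0$ by merging points of equal argument. Let $U$ be a small contractible neighborhood of $\ba_0$. Up to isomorphism, we may assume that the objects $\omega$ of $\cC_{F_0}$ avoid the arguments of all configurations in $U$. Then each $T_\omega$ is a parallel family over $U$.

\begin{lemma}\label{constant}
For generic $\ba,\ba'\in U$ and any morphism $f$ of $\cC_{F_0}$, parallel transport in $U$ takes $\bA_\ba(f)$ to $\bA_{\ba'}(f)$.
\end{lemma}

\begin{proof}
Parallel transport induces an automorphism $\Psi$ of $\cC_{F_0}$ fixing the objects. We must show that $\Psi(g)=g$ when $g$ is a dot, or moves one black point across at most one strand. By Section \ref{morphisms}, such a $g$ is represented by a chord which persists, with its orientation, throughout $U$.

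Modulo $(u,\hbar)$, continuation maps count only strips in $\MCB_O$. These preserve the homotopy class of a chord, and hence its matching and its windings. There is only one generator with given matching and windings, and it persists in the family. Therefore $\Psi(g)\equiv g$ modulo $(u,\hbar)$.

We exclude corrections using gradings, in the manner of \cite[Lem.~2.2]{LS}. The gradings of Section \ref{gradings} come from classes in $H^1(\MCB_O)$, so $\Psi(g)$ is homogeneous. By the previous paragraph it has the degree of $g$. Suppose that $\Psi(g)-g$ has a term $u^a\hbar^bh$, where $h$ is a diagram and $a+b>0$. Then
\[
\mathsf m(g)=\mathsf m(h)+2a,\qquad\mathsf r(g)=\mathsf r(h)+b,\qquad\mathsf x(g)=\mathsf x(h)-a+b.
\]
Suppose $g$ moves a strand labelled $i$ across a red strand. Since $h$ has the same ends and the same $C_i$-degree, some strand of $h$ labelled $i$ crosses that red strand too. Thus $\mathsf m(h)\ge\mathsf m(g)$. For all other $g$ we have $\mathsf m(g)\le1$. In either case $a=0$. Then $b>0$, so $g$ is an alike crossing, and $0=\mathsf x(g)\ge b$ is a contradiction.
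\end{proof}

All the morphism spaces here lie in degree zero, so the lemma gives an isomorphism of $A_\infty$ functors with nothing further to check. Taking $\ba_0$ generic shows that, within the generic locus, parallel transport agrees with the identification of KLRW categories by isotopy.

\subsection{Objects which meet the twist}

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\node[red] at (0,0) {$*$};
\node[red] at (2,0) {$*$};
\draw[thick, rounded corners=9pt] (-0.8,-1.5) node[below] {$1$} -- (-0.8,0.9) -- (1.2,0.9) -- (1.2,-0.5) -- (2.4,-0.5) -- (2.4,1.5) node[above] {$1$};
\draw[thick, rounded corners=9pt] (-0.4,-1.5) node[below] {$2$} -- (-0.4,0.5) -- (0.8,0.5) -- (0.8,-0.9) -- (2.8,-0.9) -- (2.8,1.5) node[above] {$2$};
\end{tikzpicture}
\caption{Two lines after the positive half twist. Their order is reversed in the gap.}\label{fig:zigzag}
\end{figure}

\begin{lemma}\label{zigzag}
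The positive half twist takes $T_\theta$ to an iterated extension of the objects $T_{\theta_c}[\,|c|\,]$. Its inverse takes $T_{\theta'}$ to an iterated extension of the objects $T_{\theta'_c}[-|c|\,]$.
\end{lemma}

\begin{proof}
The $n$ lines in the gap become parallel zigzags, as in Figure \ref{fig:zigzag}, and the other lines do not move. Each zigzag has a left, a middle and a right vertical part, joined by an upper and a lower arch. Its ends stay vertical during the isotopy, so they keep the standard grading.

Push the upper arches to the top of the cylinder in the order $1,\dots,n$, breaking each one by \eqref{surgery}. Each of the two resulting terms retains one of the two pieces of that zigzag, and neither piece obstructs the next arch. Then, in each term, push the remaining lower arches to the bottom and break them in the order $n,\dots,1$. The curves stay disjoint throughout, so their labels are irrelevant.

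In the end each zigzag has been replaced by its left, middle or right part, extended to a vertical line. Recording this choice by $c_k=-,0,+$ gives $T_{\theta_c}$. The chord at the top runs from the middle part to the left part, and the chord at the bottom from the middle part to the right part. The middle part is the source of both. So it is shifted by $[1]$ and the outer parts are unshifted, for a total shift of $|c|$.

For the inverse twist the picture is reflected. The lower arches now join the left parts to the middle parts, and the upper arches join the middle parts to the right parts. The middle part is the target of both chords, so it is shifted by $[-1]$.
\end{proof}

\begin{theorem}\label{halftwist}
For a positive half twist $\sigma$, there is a unique isomorphism $\rho_A(\sigma)\circ\bA\cong\bA\circ\bB$ which extends that of Lemma \ref{constant}. It respects the gradings.
\end{theorem}

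\begin{proof}
By Lemma \ref{zigzag}, $\Phi=\bA^{-1}\rho_A(\sigma)\bA$ is an equivalence $\Perf\cC\to\Perf\cC'$. Represent $\sigma$ by a short path through a configuration $\ba_0$ in which the two points have the same argument. Lemma \ref{constant} gives hypothesis (a) of Theorem \ref{recognition}. Since $n(\theta_c)=|c|\le n(\theta)$, Lemma \ref{zigzag} gives (b) and (c).
\end{proof}

\subsection{Coherence}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the $\infty$-groupoid of the categories $\Perf\cC_F$ and their $\Lambda$-linear equivalences. For $k\ge2$, the $k$-th homotopy group of a space of equivalences is $\mathrm{Ext}^{1-k}(\cC_F,\cC_F)$, computed in bimodules. This vanishes, since $\cC_F$ lies in degree zero. So the $\infty$-groupoid is a $2$-type. Consequently, an equivalence between two local systems of such categories over the $2$-skeleton of a cell complex extends over the whole complex, uniquely up to contractible choice.

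Mark a vertical line in the cylinder. Stratify the configuration space by recording which points lie on the marked line, which share an argument, the order of the arguments, and the order of the points on each vertical line. The strata are cells, and the configuration space is homotopy equivalent to the dual cell complex. An edge of this complex is a half twist or the passage of a point through the marked line. Webster's action assigns $\bB$ to the first and an isotopy to the second. By Theorem \ref{halftwist} and Lemma \ref{constant}, $\bA$ identifies the two actions over the $1$-skeleton.

The boundary of a $2$-cell is a small loop about a stratum of codimension two. Take $\ba_0$ in this stratum, and define $F_0$ as for Lemma \ref{constant}. Let $\bB_w$ be the composite of Webster's functors around the loop. Bare crossings identify $\bB_w|_{\cC_{F_0}}$ with the inclusion of $\cC_{F_0}$.

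We claim that at most one isomorphism $\bB_w\cong\mathrm{id}$ extends this identification. Two such differ by an automorphism $z$ of the identity functor with $z_\omega=1$ for all $\omega\in\cC_{F_0}$. Any $\theta$ receives a diagram $f$ without black-black crossings from some such $\omega$. Then $fz_\theta=z_\omega f=f$, so $z_\theta=1$ by Lemma \ref{wall}(3).

Webster's relations are implemented by stacking diagrams and sliding red crossings. They take diagrams with only red crossings to diagrams with only red crossings, so they are extensions of this kind. Monodromy over the $2$-cell is one too, because the $T_\omega$ are parallel over all of $U$, and the isomorphisms of Theorem \ref{halftwist} were normalized by these same families. (In particular, the extension exists over $\Lambda$.) The two actions therefore agree over the $2$-skeleton, and hence everywhere.
\end{proof}

\section{Cups and links}\label{sec:cups}

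In this section $u=\hbar=1$, and coefficients are in a field $\Bbbk$. Cut the circle at the marked point, so that the planar category $\cP$ is a subcategory of $\cC$ with the same objects. An object is \emph{violating} if its leftmost point is black. Webster's link homology is defined using the quotient $\cT$ of $\cP$ by the violating objects. We use the following results of \cite[Secs.~3--8]{Web17}.

\begin{enumerate}
\item[(W1)] The morphism spaces of $\cT$ are finite dimensional. If the red labels are minuscule, $\cT$ is quasi-hereditary, and so has finite global dimension.
\item[(W2)] For a single red point $\lambda$, the simple $\cT$-modules are absolutely irreducible. Their number is the multiplicity of the weight $\lambda-\sum d_i\alpha_i$ in $V_\lambda$. (See also \cite{KK}.)
\item[(W3)] Let $B_\cT$ be the quotient of the planar bimodule $B$ by the diagrams with a violating horizontal slice. Derived tensor product with $B_\cT$ is an equivalence, and these equivalences define a braid action $\rho_\cT$.
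\item[(W4)] For red points $\lambda,\lambda^*$ and $\sum d_i\alpha_i=\lambda+\lambda^*$, there is a simple module $L_\lambda$ which vanishes unless all black points lie between the red ones. The functor of $\ell$ adjacent cups takes $\Bbbk$ to $S=L_{\lambda_1}\boxtimes\dots\boxtimes L_{\lambda_\ell}$, extended by zero to the objects with a black point outside the arcs. Caps are given by derived tensor product with the reflected module. Hence, up to an overall shift,
\[
\mathcal K(\overline\beta)^\vee\cong H^*\Hom_\cT(\rho_\cT(\beta)S,S').
\]
\end{enumerate}

\subsection{From the cylinder to the plane}

For minuscule labels, the cylindrical and planar link invariants were compared in \cite[Thm.~F]{Web22}. The next two lemmas make the comparison for all dominant labels.

\begin{lemma}\label{induction}
The functor $\Ind=\cC\otimes_\cP-$ is exact, and intertwines the planar and cylindrical braiding functors. Moreover $S\to\Ind S$ is an isomorphism of $\cP$-modules.
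\end{lemma}

\begin{proof}
Identify the cut circle with $(0,1)$, and fix $\theta'$. Choose an increasing homeomorphism $\kappa:\R\to(0,1)$ which fixes the red points and the points of $\theta'$. Let $\tau$ run over the labelled subsets of $\R$ which project bijectively to $\theta'$. Each $\kappa(\tau)$ is a planar object, and straight lines from $\tau$ to $\kappa(\tau)$ give a diagram in $\cC(\theta',\kappa(\tau))$.

Stack this diagram on a taut planar diagram, and lift to the universal cover. Two strands whose bottom ends lie in the same fundamental domain can cross only in the planar part. Any other two can cross only in the straight part. So the result is taut, and every choice of lifted ends occurs exactly once. Lemma \ref{basis} gives
\[
\cC(\theta',-)\cong\bigoplus_\tau\cP(\kappa(\tau),-),\qquad B^{cyl}(\theta',-)\cong\bigoplus_\tau B^{pl}(\kappa(\tau),-).
\]
Thus $(\Ind M)(\theta')=\bigoplus_\tau M(\kappa(\tau))$ and $B^{cyl}=\cC'\otimes_{\cP'}B^{pl}$. This proves the first two claims. Unless $\tau\subset(0,1)$, the object $\kappa(\tau)$ has a black point to the left or to the right of all the red points, so $S$ vanishes on it. This proves the last claim.
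\end{proof}

We write $\cup_W=\Ind S$ for $S$ regarded as a cylindrical module.

\begin{lemma}\label{cyclotomic}
Pullback from the derived category of $\cT$-modules to that of $\cP$-modules is fully faithful, and intertwines the braiding functors. It preserves perfect complexes.
\end{lemma}

\begin{proof}
For non-violating $\theta$, put $M_\theta=\cT(-,\theta)$. We claim that $M_\theta$ has a resolution over $\cP$, of length at most the number $|\vec d\,|$ of black points, with $\theta$ in degree zero and finite sums of violating objects in the other degrees. We build $\theta$ from left to right, starting with the trivial case of a single red point.

Suppose the claim holds for $M=M_\theta$. Adding a red point $\nu$ on the right, or a black point $i$ on either side, defines induction functors which we denote $M\nu$, $Mi$ and $iM$. By Lemma \ref{basis} they are exact, with
\[
(M\nu)(\theta')=M(\theta'\setminus\nu),\qquad(Mi)(\theta')\cong\bigoplus_kM(\theta'\setminus k)[x]\cong(iM)(\theta')
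\]
as vector spaces. Here $k$ runs over the black points of $\theta'$ labelled $i$, and $x$ is the dot on the new strand. The module $M\nu$ vanishes on violating objects, so the induced resolution shows that it is $M_{\theta\nu}$. This proves the claim for $\theta\nu$.

For a black point we use a version of the exact sequence of Kang and Kashiwara \cite{KK}:
\begin{equation}\label{KKseq}
0\to iM\xrightarrow{\ \phi\ }Mi\to M_{\theta i}\to0.
\end{equation}
The map $\phi$ is given by the diagram which takes the new strand from the top left to the bottom right. Sliding a dot or a crossing past this diagram produces correction terms in which an old black strand travels to the far left instead. These terms factor through a violating configuration of the old strands, so they annihilate $M$. Hence $\phi$ is well defined and commutes with $x$.

On a violating $\theta'$, only the summand in which $k$ is the leftmost point can be nonzero, and $\phi$ is the identity on it. So the kernel and cokernel of $\phi$ are $\cT$-modules. The cokernel is a quotient of $\theta i$ by a submodule generated on violating objects, so it is $M_{\theta i}$. The sum of all the dots is central and has positive $J$-degree, so it is nilpotent on $\cT$-modules by (W1). On $iM$ it acts as $x$ plus an operator on $M$, which is injective. Thus the kernel is zero. This proves \eqref{KKseq}, and the cone of the induced resolutions proves the claim for $\theta i$.

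The claim shows that $M_\theta$ is perfect over $\cP$, and that $\Hom_\cP(M_\theta,N)=N(\theta)$ for every complex $N$ of $\cT$-modules. Full faithfulness follows.

For the braiding, let $Z$ be the ring of polynomials in the dots which are symmetric in each label. It is a polynomial ring in $|\vec d\,|$ variables, and acts centrally on $\cP$ and $B$. By the claim and Lemma \ref{basis}, $(B\otimes^L_\cP M_\theta)(\theta')$ is a complex of finite free $Z$-modules of length at most $|\vec d\,|$. Its homology is killed by the annihilator of $M_\theta$, so has finite length by (W1). By the acyclicity lemma \cite{PS}, the homology lies in degree zero. Thus $B\otimes^L_\cP\cT=B\otimes_\cP\cT$.

If $\theta'$ is violating, so are all the $\theta'_c$. By Proposition \ref{resolution} turned upside down, $B\otimes_\cP\cT$ therefore vanishes on $\theta'$. Hence it equals $B_\cT$. So pullback intertwines the positive braidings, and therefore also their inverses.
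\end{proof}

\subsection{Characterizing the cups}

\begin{lemma}\label{simple}
The module $\cup_W$ is the only simple $\cC$-module which vanishes on all objects with a black point outside the arcs. Every module with this vanishing property has a finite filtration by direct sums of copies of $\cup_W$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the quotient of $\cC$ by these objects. Every red-black crossing is zero in $\mathcal Q$. So $\mathcal Q$ splits according to the sums $\gamma_1,\dots,\gamma_\ell$ of the simple roots labelling the black points in each arc. Each piece is a quotient of the tensor product, over $k$, of the categories $\cT$ for the single red point $\lambda_k$ and dimension vector $\gamma_k$. In particular $\mathcal Q$ is finite dimensional.

By (W2), a piece is zero unless each $\lambda_k-\gamma_k$ is a weight of $V_{\lambda_k}$. This forces $\gamma_k\le\lambda_k+\lambda_k^*$. Our choice of $\vec d$ then forces equality for all $k$. The lowest weight space of $V_{\lambda_k}$ is one dimensional, so by (W2) the tensor product has just one simple module. It is $S$.
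\end{proof}

\begin{proof}[Proof of Theorem \ref{links}]
The functor $\bA$ identifies modules over $\cF_\ba$ with complexes of $\cC$-modules. If $L$ is nonzero and supported on the arcs, Lemma \ref{simple} applies to each of its cohomology modules. So its rank is at least that of $\cup_W$, with equality exactly when $L$ is a shift of $\cup_W$. This proves the existence and uniqueness of $\cup_A$, and identifies it with $\bA(\cup_W)$.

For minuscule labels, $S$ is perfect over $\cT$ by (W1), and hence over $\cP$ by Lemma \ref{cyclotomic}. So $\cup_W=\Ind S$ is perfect, and $\cup_A\in\cF_\ba$.

Finally, Theorem \ref{main}, Lemma \ref{induction} and Lemma \ref{cyclotomic} give in turn
\begin{align*}
\Hom(\rho_A(\beta)\cup_A,\cup_A')&\cong\Hom_\cC(\rho_W(\beta)\Ind S,\ \Ind S')\\
&\cong\Hom_\cP(\rho_W(\beta)S,S')\cong\Hom_\cT(\rho_\cT(\beta)S,S').
\end{align*}
These isomorphisms respect the $J$-grading, and we conclude by (W4).
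\end{proof}

The first of these isomorphisms holds for annular braids too. For minuscule labels, it identifies the symplectic pairing with the one defining the annular link invariant of \cite{Web22}.

\begin{remark}\label{branes}
Suppose the labels are minuscule. Let $L$ be any object of $Fuk(\MCB,\mathcal W_\ba)$ which is supported on the arcs, and whose Floer cohomology with some $T_\theta$ has rank one. By Lemma \ref{simple}, the module defined by $L$ is $\cup_A$ up to shift. So $L$ may be used as the second argument in Theorem \ref{links}, whether or not it is known to lie in $\cF_\ba$.

Aganagic has proposed generalized intervals and nested figure-eights as representatives for the caps and cups \cite{AgaICM}. In higher rank these run into the divisors removed from $\MCB_O$, so the multicurve formalism does not cover them, and we have not shown that they define objects of the Fukaya category. Once they are constructed as objects, the criterion above is all that needs to be checked.
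\end{remark}

\end{document}
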